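\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}

\title[Simple Spectrum in Every Characteristic]{Simple Spectrum of Sample Covariance Matrices in Every Characteristic}
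\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be the sample covariance matrix $M^{\T}M$ of a rectangular random $0/1$ matrix, or a random symmetric $0/1$ matrix. Over the real numbers, $A$ is known to have simple spectrum with high probability. We describe the degenerate eigenspaces of $A$ over all fields simultaneously. In particular, the probability that every eigenspace of $A$ over every field is a line tends to $\prod_{j\ge1}\zeta(2j)^{-1}=0.5491\ldots$. We also prove a formula conjectured by Lvov and Van Werde for the probability that $A$ has simple spectrum modulo a given prime. In odd characteristic, the results apply to the Erd\H{o}s--R\'enyi graph $G(n,1/2)$ as well. The main new ingredient is a geometric sieve for the discrete cube.
\end{abstract}

\maketitle

\section{Introduction}

A random symmetric matrix is not expected to have repeated eigenvalues, even when its entries take only two values. Tao and Vu \cite{TV} proved this for Wigner matrices and random graphs, answering a question of Babai, and quantitative versions were given in \cite{NTV,CJMS}. The corresponding statement for singular values was conjectured by Vu \cite{Vu}. It was proved by Christoffersen, Luh, O'Rourke and Shearer \cite{CLOS}, who bounded the gaps between the eigenvalues of sample covariance matrices from below, and independently by Han \cite{Han}.

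An integer matrix $A$ has a spectrum over every field, and these results concern only characteristic zero. The squared product of the differences of the eigenvalues is an integer, the discriminant, and two eigenvalues collide modulo each of its prime factors. Over $\mathbb{R}$, a collision always produces an eigenspace of dimension at least two. In characteristic $p$ it may or may not. We ask for which primes $p$ and which $\theta\in\overline{\FF}_p$ such a degenerate eigenspace occurs.

Earlier work restricts $p$ or $\theta$. For symmetric matrices, Wood \cite{Wood} found the limiting law of the corank modulo a fixed prime. Ferber, Jain, Sah and Sawhney \cite{FJSS} treated $\theta\in\FF_p$ for $2<p\le\exp(cn^{1/4})$; see \cite{LMN,Eb} for matrices with independent entries. Nguyen and Wood \cite{NW} handled all primes at once for the single eigenvalue $\theta=0$. Xiang's recent proof \cite{Xiang} that almost all graphs are determined by their generalized spectrum also has to deal with all primes, for a different question, and uses Fourier analysis over finite rings together with Seidel switching. Lvov and Van Werde \cite{LV} conjectured the limiting probability that a random symmetric $0/1$ matrix has simple spectrum modulo a given prime. They point out that even this involves infinitely many possible eigenvalues.

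In this paper, we let both $p$ and $\theta$ vary without restriction. We show that the degenerate eigenspaces converge in distribution to an explicit finite random set, and we prove the formula of Lvov and Van Werde. Like \cite{TV,NTV,CLOS}, we expose the last row of the matrix. The union bounds used there and in \cite{NW} are no longer available, and we replace them with a sieve based on an auxiliary polynomial.

\subsection{Notation}
The letter $p$ always denotes a prime. For $y\in\FF_p$, we put $e_p(y)=\exp(2\pi iy/p)$ and write $\|y\|$ for the distance from $y/p$ to the nearest integer. Over any ring, $z\cdot w=\sum z_iw_i$, and $z$ is \emph{isotropic} if $z\cdot z=0$. The standard basis vectors are $\mathbf e_i$, their sum is $\one$, and $\chi_A(t)=\det(t-A)$.

A pair $(p,\theta)$, up to Galois conjugacy, is the same as a maximal ideal $\mm=(p,\phi)$ of $\ZZ[t]$, where $\phi$ is the minimal polynomial of $\theta$. We write $\FF_\mm=\ZZ[t]/\mm$, let $\theta$ be the image of $t$ in this field, and set
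\[
q=q_\mm=|\FF_\mm|,\qquad E_\mm(A)=\ker(\theta-A)\subset\FF_\mm^n,\qquad d_\mm(A)=\dim E_\mm(A).
\]
At most $q$ maximal ideals have a residue field of size $q$.

Asymptotic notation refers to $n\to\infty$, and $n$ is always large. The positive constants $C,c$ may change from line to line. They may depend on the constant $\kappa$ below, and on any primes or ideals that have been declared fixed.

\subsection{The model and assumptions}

\begin{assumption}\label{model}
Fix $0<\kappa\le1/2$. The $n\times n$ matrix $A$ is one of the following.
\begin{enumerate}
\item[(a)] $A=M^\T M$, where $M$ is uniform on $\{0,1\}^{m\times n}$ and $(1+\kappa)n\le m\le n/\kappa$.
\item[(b)] $A$ is a uniformly random symmetric $0/1$ matrix.
\item[(c)] $A$ is the adjacency matrix of $G(n,1/2)$.
\end{enumerate}
In models (a) and (b), every prime is called \emph{admissible}. In model (c), the odd primes are. A maximal ideal is admissible if the prime it contains is.
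\end{assumption}

The prime $2$ is exceptional in model (c), where $\chi_A$ modulo $2$ is always a square or $t$ times a square.

\subsection{Main results}
For $a\ge0$, let
\[
(q)_a=\prod_{i=1}^a(q^i-1),\qquad \pi_q(a)=\frac1{(q)_a}\prod_{j\ge1}(1-q^{1-2j}).
\]

\begin{theorem}[Main result]\label{main}
Let $A$ satisfy Assumption \ref{model}. For every $Y\ge1$,
\begin{equation}\label{tail}
\PP\big(d_\mm(A)\ge2\text{ for some admissible $\mm$ with }q_\mm>Y\big)\le C/Y+C\exp(-n^c).
\end{equation}
For finitely many fixed admissible ideals, the variables $d_\mm(A)$ converge jointly to independent variables with laws $\pi_{q_\mm}$. Consequently, for every set $\mathcal S$ of admissible ideals, finite or not,
\begin{equation}\label{euler}
\lim_{n\to\infty}\PP\big(d_\mm(A)\le1\text{ for all }\mm\in\mathcal S\big)=\prod_{\mm\in\mathcal S}\prod_{j\ge1}\big(1-q_\mm^{-2j-1}\big).
\end{equation}
\end{theorem}

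The point of \eqref{tail} is that neither the characteristic nor the degree of the eigenvalue is bounded. A repeated real eigenvalue gives $d_\mm(A)\ge2$ for some $\mm$ above every prime. Thus \eqref{tail} contains the simplicity of the real spectrum, with a probability bound of the same form as in \cite{CLOS}.

\begin{corollary}\label{allfields}
In models \textup{(a)} and \textup{(b)}, the probability that every eigenspace of $A$ over every field is one-dimensional tends to
\[
\frac1{\zeta(2)\zeta(4)\zeta(6)\cdots}=0.5491\ldots.
\]
For $G(n,1/2)$ and all fields of characteristic different from $2$, the limit is $\prod_{p>2}\prod_{j\ge1}(1-p^{-2j})=0.7975\ldots$.
\end{corollary}

Our second result concerns algebraic multiplicities.

\begin{theorem}\label{fixed}
Let $A$ satisfy Assumption \ref{model}, and fix an admissible prime $p$. Then
\[
\lim_{n\to\infty}\PP\big(A\text{ has $n$ distinct eigenvalues in }\overline{\FF}_p\big)=\Big(1-\frac1p\Big)\prod_{j\ge1}\big(1-p^{-2j}\big).
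\]
\end{theorem}

In model (b), this is the first formula in the conjecture on discriminants in \cite[Section 1.1.2]{LV}.

\subsection{Proof Strategy}
Consider model (b), and write $A=\left(\begin{smallmatrix}B&x\\x^\T&a\end{smallmatrix}\right)$. If $\theta$ has a two-dimensional eigenspace for $A$, then $B$ has an eigenvector with eigenvalue $\theta$ that is orthogonal to $x$. Over $\mathbb R$ there are fewer than $n$ eigenvalues to test. If $\theta$ is a fixed integer, only the primes dividing $\chi_B(\theta)$ matter. In both cases a short list is known before $x$ is revealed, and anti-concentration finishes the argument.

There is no such list here, since $B$ has eigenvalues modulo every prime. Let $\lambda$ be a real eigenvalue of $B$, with an eigenvector $u$ over $\ZZ[\lambda]$. Orthogonality holds at every prime ideal dividing $u\cdot x$, so we need a second equation, which is quadratic in $x$. The task is to show that the values of a linear and a quadratic polynomial have no large common prime factor. The geometric sieve of Ekedahl and Poonen \cite{Ek,Po} solves such problems by eliminating one variable and letting it run over a long interval. Our variables take two values, and the probability to be beaten is the reciprocal of a power of $n$.

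We split $x=\alpha+\beta$, where $\alpha$ is supported on $b$ coordinates. The two equations involve $\beta$ only through $b+2$ quantities $\Psi(\beta)$, and each of the $2^b$ values of $\alpha$ defines an affine subspace of codimension two in these quantities. Siegel's lemma gives a polynomial $F$ of degree about $2^{b/2}$ and controlled height that vanishes on all these subspaces. The prime factors of the single number $F(\Psi(\beta))$ then form a list that is valid for every $\alpha$ and is much shorter than $2^b$.

It remains to show that $F(\Psi(\beta))\ne0$. This is delicate, because the degree of $F$ far exceeds the dimension of the cube. We reduce modulo a prime above $2$, where $\Psi$ becomes additive and high powers of its coordinates become products of independent linear forms. Small residue fields are handled separately by Fourier analysis.

\subsection{Applications}
In exact linear algebra, Krylov methods such as Wiedemann's algorithm \cite{Wi} compute the minimal polynomial of a matrix modulo a prime. This is the characteristic polynomial exactly when all eigenspaces over $\overline\FF_p$ are lines. By \eqref{tail}, with probability $1-O(1/Y)-o(1)$ no admissible prime beyond $Y$ is unlucky in this sense.

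Simple spectrum also says that the only real matrices commuting with $A$ are the polynomials in $A$. The first part of the next corollary is the integral form of this statement.

\begin{corollary}
In models \textup{(a)} and \textup{(b)}, the following hold.
\begin{enumerate}
\item The probability that every integer matrix commuting with $A$ lies in $\ZZ[A]$ tends to $\prod_{j\ge1}\zeta(2j)^{-1}$.
\item The probability that $\ZZ^n/(A-k)\ZZ^n$ is cyclic for all $k\in\ZZ$ simultaneously tends to $\prod_p\prod_{j\ge1}(1-p^{-2j-1})^p$.
\end{enumerate}
\end{corollary}

\begin{proof}
The property in (1) holds exactly when $A$ has simple real spectrum and $\ZZ[A]$ contains all integer matrices in $\QQ[A]$. Equivalently, $I,A,\dots,A^{n-1}$ are linearly independent modulo every prime, which is the event in Corollary \ref{allfields}. For (2), apply \eqref{euler} to the set of all ideals $(p,t-k)$.
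\end{proof}

Taking only the ideals $(p,t)$ recovers the constant $\prod_{j\ge1}\zeta(2j+1)^{-1}$ of \cite{NW}.

\subsection{Outline}
Section \ref{sec:tools} compares $A$ with a uniform symmetric matrix over a finite field. Small residue fields are treated in Section \ref{sec:small}, and the sieve for large ones is developed in Section \ref{sec:large}. The main results are deduced in Section \ref{sec:proofs}.

\section{Anti-concentration tools}\label{sec:tools}

Throughout, we use the parameters
\[
b=\lfloor n^{1/400}\rfloor,\qquad r=b^3,\qquad X=\exp(r^4),\qquad D=\lceil2^{3b/5}\rceil .
\]
An event is \emph{likely} if its probability is $1-O(e^{-cb})$. The entries of $A$ are at most $n^2$, and its eigenvalues are at most $n^3$ in absolute value. The proofs in this section and the next apply without change, and with the same parameters, to matrices of any size between $n/2$ and $n$.

For a vector or matrix $Y$ over $\FF_p$, define its \emph{energy} $\cE(Y)$ to be the sum of $\|y\|^2$ over its entries $y$. The function $\sqrt{\cE}$ is subadditive. The first step of the next proof is a sampling argument in the spirit of the container method of \cite{CMMM}.

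\begin{lemma}\label{lowrank}
Fix $\gamma>0$. There is $c>0$ such that, for large $\nu$, all $\rho\ge1$ and all $p$ with $p^\rho\le\exp(\nu^{1/10})$,
\[
\sum_{Y\in\FF_p^{\nu\times\nu},\ \rank Y=\rho}e^{-\gamma\cE(Y)}\le p^{\rho\nu}e^{-c\nu}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. At most $p^{\rho\nu}e^{o(\nu)}$ matrices have rank at most $\rho$ and energy at most $4\nu^{3/2}$.}
Write $Y_{ij}=u_i\cdot v_j$ with $u_i,v_j\in\FF_p^\rho$, and put $\eta=\nu^{-1/4}$. By Hoeffding's inequality and a union bound, there is a multiset $J$ of $\lceil\nu^{3/5}\rceil$ indices such that, for every $u\in\FF_p^\rho$, the averages of $\|u\cdot v_j\|^2$ over $J$ and over all $j$ differ by at most $\eta$. Let
\[
\mathcal U=\{u:\EE_{j\in J}\|u\cdot v_j\|^2\le2\eta\},\qquad
\mathcal V=\{v:\EE_{u\in\mathcal U}\|u\cdot v\|^2\le\sqrt\eta\}.
\]
These sets are determined by $(v_j)_{j\in J}$, so there are $e^{o(\nu)}$ possibilities for them.

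If $u_i\notin\mathcal U$, then row $i$ has energy greater than $\eta\nu$, so there are at most $4\nu^{3/4}$ such indices. Since $\sum_j\EE_{u\in\mathcal U}\|u\cdot v_j\|^2\le3\eta\nu$, at most $3\nu^{7/8}$ of the $v_j$ lie outside $\mathcal V$. The positions and values of all these exceptions can be chosen in $e^{o(\nu)}$ ways. Finally, $|\EE_{u\in\mathcal U}e_p(u\cdot v)|\ge1-20\sqrt\eta$ for $v\in\mathcal V$, so Parseval's identity gives $|\mathcal U||\mathcal V|\le(1+o(1))p^\rho$. This proves the claim.

\emph{Step 2. At most $2^{-\nu/2}p^{\rho\nu}e^{o(\nu)}$ matrices have rank $\rho$ and energy at most $\nu/400$.}
If such a matrix $Y$ has at least $\sqrt\nu$ nonzero rows, one of them has energy at most $\sqrt\nu$. Otherwise, every column has energy at most $\sqrt\nu$. At the cost of a factor $2$, assume that row $i_0$ is nonzero and has energy at most $\sqrt\nu$. Doubling it repeatedly if necessary, we find a multiple $y$ of this row with $1/9\le\cE(y)\le\sqrt\nu$.

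Add $y$ to an arbitrary set $\sigma$ of rows other than row $i_0$. The resulting matrix $Y'$ is among those counted in Step 1. Given $Y'$, there are at most $\nu p$ choices of $(i_0,y)$. All but $0.09\nu$ rows of $Y$ have energy less than $1/36$, and such a row belongs to $\sigma$ exactly when its energy in $Y'$ is at least $1/36$. So $Y'$ determines $\sigma$ up to $0.09\nu$ elements, which leaves at most $2^{\nu/2}$ choices. Each $Y$ gives $2^{\nu-1}$ pairs $(Y,\sigma)$, and the claim follows.

We now split the sum by energy. Use Step 2 up to $\nu/400$, Step 1 between $\nu/400$ and $4\nu^{3/2}$, and the trivial count $p^{2\rho\nu}$ beyond that.
\end{proof}

\begin{lemma}\label{pairs}
Let $p^K\le\exp(\nu^{1/10})$, and let $V_1,V_2$ range over $\FF_p^{\nu\times K}$. Then at most $p^{K\nu}e^{o(\nu)}$ pairs satisfy $V_1V_2^\T=0$, and for fixed $\gamma>0$,
\[
\sum_{V_1V_2^\T\ne0}e^{-\gamma\cE(V_1V_2^\T)}\le p^{K\nu}e^{-c\nu}.
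\]
\end{lemma}

\begin{proof}
By Lemma \ref{lowrank}, it suffices to show that a matrix $Y$ of rank $\rho\ge0$ has at most $p^{(K-\rho)\nu}e^{o(\nu)}$ factorizations $V_1V_2^\T$. In $e^{o(\nu)}$ ways, specify the positions and values of rows of $V_i$ that form a basis of its row space $N_i$. The pairing between $N_1$ and $N_2$ has rank $\rho$, so $\dim N_1+\dim N_2\le K+\rho$. Given $Y$, each row of $V_i$ has at most $p^{\dim N_i-\rho}$ possible values.
\end{proof}

Let $U_p$ be a uniform symmetric matrix over $\FF_p$. Let $U^0$ be a uniform alternating matrix over $\FF_2$, that is, a symmetric matrix with zero diagonal. Both laws are invariant under congruence, so for an $n\times k$ matrix $Z$ of rank $k$,
\begin{equation}\label{unif}
\begin{aligned}
\PP(U_pZ=Y)&=p^{-nk+\binom k2}&&\text{if $Z^\T Y$ is symmetric},\\
\PP(U^0Z=Y)&=2^{-nk+\binom{k+1}2}&&\text{if $Z^\T Y$ is alternating},
\end{aligned}
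\end{equation}
and these probabilities vanish otherwise.

A \emph{counting function} modulo $p$ is a function
\[
\Phi(A)=\#\{Z\in\mathcal Z:AZ=Y(Z)\},
\]
where $p^k\le X^2$, the set $\mathcal Z\subset\FF_p^{n\times k}$ is arbitrary, and so is the map $Y\colon\mathcal Z\to\FF_p^{n\times k}$.

\begin{proposition}\label{compare}
Uniformly over admissible primes $p$ and counting functions $\Phi$,
\[
\EE\Phi(A)=\EE\Phi(U_p)+O(e^{-cn}).
\]
For a fixed finite set of admissible primes, $\EE\prod_p\Phi_p(A)=\prod_p\EE\Phi_p(U_p)+O(e^{-cn})$. In model \textup{(a)}, the total variation distance between $A\bmod2$ and $U_2$ is $O(e^{-cn})$.
\end{proposition}

\begin{proof}
We first consider one prime, in model (b) or (c). We have
\[
\Phi(A)=p^{-nk}\sum_{Z\in\mathcal Z}\sum_{W\in\FF_p^{n\times k}}e_p\big(\tr W^\T(AZ-Y(Z))\big).
\]
In terms of the rows of $Z$ and $W$, the entry $a_{ij}$ with $i<j$ has frequency $w_i\cdot z_j+z_i\cdot w_j$, and $a_{ii}$ has frequency $w_i\cdot z_i$. If $I,J$ are disjoint sets of $\nu=\lfloor n/2\rfloor$ indices, the frequencies on $I\times J$ form a matrix $V_1V_2^\T$ as in Lemma \ref{pairs}, with $K=2k$. The first part of that lemma gives $\EE\Phi(U_p)\le e^{o(n)}$. Applied with $2k$ columns, it also gives $\EE\Phi(U_p)^2\le e^{o(n)}$.

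Replace the off-diagonal entries by uniform elements of $\FF_p$, one at a time. At each step, choose $I\times J$ to contain the entry being replaced. Only terms with $V_1V_2^\T\ne0$ change. The Fourier coefficient of any entry at frequency $y$ has modulus at most $|\cos(\pi y/p)|\le e^{-\|y\|^2}$. By Lemma \ref{pairs}, each replacement changes the expectation by $O(e^{-cn})$.

After this, the surviving terms are those in which the vectors $v_i=(z_i,w_i)$ are pairwise orthogonal for the form $w\cdot z'+z\cdot w'$. If $p=2$, we are in model (b) and the diagonal is already uniform. If $p$ is odd, the diagonal matters only when some $v_i$ is not orthogonal to itself. The other vectors then lie in a nondegenerate space of dimension $2k-1$. By Lemma \ref{pairs} with $K=2k-1$, these terms contribute at most $p^{-n/2}e^{o(n)}$.

In model (a), we replace the entries of $M$ one at a time. Choose a block $M_1$ of $n$ rows that contains the current entry, and condition on the other rows, so that $A=M_1^\T M_1+A_0$. Then $\Phi(A)$ counts the pairs $(Z,Z')$ with $M_1Z=Z'$ and $M_1^\T Z'=Y(Z)-A_0Z$. Fourier inversion in both equations gives a factor $p^{-2nk}$ and frequencies $w_i'\cdot z_j+z_i'\cdot w_j$. So Lemma \ref{pairs} applies with $\nu=n$ and $K=2k$, and we may assume that $M$ is uniform over $\FF_p$.

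The Fourier coefficients of the law of $M^\T M$ are now $(\EE_xe_p(Q(x)))^m$, where $Q$ ranges over quadratic forms on $\FF_p^n$. A nonzero Gauss sum has modulus $p^{-\rho/2}$, where $Q$ factors through a quotient of dimension $\rho$, and at most $4p^{\rho n}$ forms factor in this way. Hence the density of $M^\T M$ with respect to $U_p$ differs from $1$ in squared $L^2$ norm by at most $4\sum_{\rho\ge1}p^{\rho(n-m)}=O(e^{-cn})$. This gives the total variation bound. With the Cauchy--Schwarz inequality and the bound on $\EE\Phi(U_p)^2$, it also gives the comparison.

For a fixed set of primes with product $P$, replace the entries by uniform residues modulo $P$ instead. There is $\gamma=\gamma(P)>0$ such that $|\cos(\pi\sum_py_p/p)|\le\prod_pe^{-\gamma\|y_p\|^2}$. The bounds above therefore factor over the primes. In each error term, one factor is $O(e^{-cn})$ and the others are $e^{o(n)}$. After the replacement, different primes are independent.
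\end{proof}

\begin{lemma}\label{krylov}
Fix an admissible prime $p$. Let $v_1,\dots,v_s\in\FF_p^n$ be deterministic and linearly independent, with $s\le r$. With probability $1-O(e^{-cn})$, the vectors $A^jv_i$ with $i\le s$ and $0\le j\le2r$ are linearly independent. The same holds over $\FF_2$ for $A_0+U^0$, where $A_0$ is any deterministic matrix.
\end{lemma}

\begin{proof}
A dependence has the form $\sum_{j\le k}A^jy_j=0$, where $k\le2r$, the $y_j$ lie in the span of the $v_i$, and $y_k\ne0$. Put $z_1=y_k$ and $z_{j+1}=Az_j+y_{k-j}$, so that $z_{k+1}=0$. Let $j$ be the first index for which $z_{j+1}$ is a linear combination of $z_1,\dots,z_j$. There are $e^{o(n)}$ choices of $k$, $j$, the $y_i$ and the coefficients of this combination.

For each choice, $Z=(z_1,\dots,z_j)$ has rank $j$, has a prescribed first column, and solves an equation $AZ=Y(Z)$. By \eqref{unif}, the expected number of such $Z$ is at most $p^{-n+j^2}$ for $U_p$ and for $A_0+U^0$. Proposition \ref{compare} transfers the bound to $A$.
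\end{proof}

\section{Small residue fields}\label{sec:small}

If $d_\mm(A)=1$, then $\adj(\theta-A)$ is a nonzero multiple of $zz^\T$, where $z$ is the eigenvector. Its trace is $\chi_A'(\theta)$. Therefore
\begin{equation}\label{double}
\theta\text{ is a multiple root of }\chi_A\iff d_\mm(A)\ge2\text{ or $E_\mm(A)$ is an isotropic line}.
\end{equation}

Following Wood \cite{Wood}, we obtain limiting laws from moments. For a symmetric $j\times j$ matrix $\Gamma$ over $\FF_\mm$, let $N_\mm(\Gamma)$ be the number of linearly independent $j$-tuples in $E_\mm(A)$ with Gram matrix $\Gamma$.

\begin{lemma}\label{moments}
If $\mm$ is admissible and $q^j\le X^2$, then $\EE N_\mm(\Gamma)=q^{-j}+O(e^{-cn})$. For fixed distinct admissible ideals and fixed matrices $\Gamma_\mm$ of sizes $j_\mm$, we have $\EE\prod N_\mm(\Gamma_\mm)\to\prod q_\mm^{-j_\mm}$.
\end{lemma}

\begin{proof}
Consider the ideals above one prime $p$, and put $p^k=\prod q_\mm^{j_\mm}$. Write the eigenvectors in $\FF_p$-bases of the fields $\FF_\mm$. This turns the tuples into a matrix $Z\in\FF_p^{n\times k}$ with $AZ=Z\Theta$, where $\Theta$ represents multiplication by $t$. Over $\overline\FF_p$, a fixed invertible column transformation turns $Z$ into the list of all Galois conjugates of the eigenvectors.

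Eigenspaces for distinct eigenvalues are independent and orthogonal. So the tuples are independent exactly when $\rank Z=k$. Prescribing the $\Gamma_\mm$ amounts to prescribing $Z^\T Z=\Gamma_0$ for one symmetric matrix $\Gamma_0$. This matrix is Galois invariant, hence defined over $\FF_p$, and $\Gamma_0\Theta$ is symmetric.

We have thus expressed the product as a counting function, and by Proposition \ref{compare} we may replace $A$ by $U_p$. A nonzero quadratic form has a Gauss sum of modulus at most $p^{-1/2}$. So a uniform $Z$ has rank $k$ and Gram matrix $\Gamma_0$ with probability $p^{-\binom{k+1}2}+O(2^{-n/2})$. By \eqref{unif}, the expectation is $p^{\binom k2}$ times this probability, which is $p^{-k}+O(e^{-cn})$.
\end{proof}

A space of dimension $j$ has $|\GL_j(\FF_q)|\ge q^{j^2}/4$ bases. By Markov's inequality and \eqref{double}, every admissible $\mm$ therefore satisfies
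\begin{align}
\PP(d_\mm(A)\ge1)&\le Cq^{-1}&&\text{if }q\le X^2,\label{one}\\
\PP(d_\mm(A)\ge2)&\le Cq^{-3}&&\text{if }q\le X,\label{two}\\
\PP(\theta\text{ is a multiple root of }\chi_A)&\le Cq^{-2}&&\text{if }q\le X.\label{three}
\end{align}
The exponentially small errors have been absorbed, since $X=e^{o(n)}$.

\begin{proposition}\label{local}
For finitely many fixed admissible ideals, the variables $d_\mm(A)$ are asymptotically independent with laws $\pi_{q_\mm}$. The events that $\theta$ is not a multiple root of $\chi_A$ are also asymptotically independent, with limiting probabilities $(1-q^{-2})\prod_{j\ge1}(1-q^{-2j-1})$.
\end{proposition}

\begin{proof}
Write $d=d_\mm(A)$, and let $\iota$ be the number of isotropic lines in $E_\mm(A)$. The $q$-binomial theorem gives
\[
1_{d=a}=\sum_{i\ge0}(-1)^iq^{\binom i2}\gb da\gb{d-a}i,\qquad
1_{d=\iota=1}=\sum_{i\ge0}(-1)^iq^{\binom i2}\,\iota\gb{d-1}i ,
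\]
where the brackets are Gaussian binomial coefficients. The product $\gb da\gb{d-a}i$ counts flags. It equals $\gb{a+i}a/|\GL_{a+i}(\FF_q)|$ times the sum of $N_\mm(\Gamma)$ over all $\Gamma$ of size $a+i$. By Lemma \ref{moments}, its mean tends to $1/((q)_a(q)_i)$. The quantity $\iota\gb{d-1}i$ is the same expression with $a=1$, restricted to $\Gamma_{11}=0$, so its limiting mean is $1/q$ times as large. Mixed moments over different ideals factor in the limit.

All moments of $q^d$ are bounded, again by Lemma \ref{moments}. Hence the vector of pairs $(d,\iota)$ is tight, and every subsequential limit has the mixed moments just computed. Since $q^{\binom i2}/(q)_i\le4q^{-i}$, we may take expectations in the two series term by term, and likewise in their products over the ideals. Euler's identities give
\[
\sum_{i\ge0}\frac{(-1)^iq^{\binom i2}}{(q)_i}=\prod_{j\ge1}(1+q^{-j})^{-1}=\pi_q(0).
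\]
This proves the independence, and shows that $\PP(d=a)\to\pi_q(a)$ and $\PP(d=\iota=1)\to\pi_q(1)/q$. By \eqref{double}, the last limit in the statement is $\pi_q(0)+(1-1/q)\pi_q(1)=(1+1/q)\pi_q(0)$.
\end{proof}

The next lemma uses a union bound over algebraic integers, as in \cite{OW}.

\begin{lemma}\label{lowdegree}
It is likely that every real eigenvalue of $A$ has degree greater than $r$ over $\QQ$.
\end{lemma}

\begin{proof}
There are $\exp(O(r^2\log n))$ nonconstant monic integer polynomials of degree at most $r$ whose roots lie in $[-n^3,n^3]$. Choose a prime $p\in[e^{r^3},2e^{r^3}]$. Each of these polynomials lies in a maximal ideal above $p$ with $p\le q\le p^r\le X^2$. By \eqref{one}, it divides $\chi_A$ with probability at most $C/p$.
\end{proof}

The sieve needs the following information modulo $2$, in all three models.

\begin{lemma}\label{modtwo}
The following events are likely.
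\begin{enumerate}
\item For every $\mm=(2,\phi)$ with $\deg\phi>b$, we have $d_\mm(A)\le1$. In models \textup{(a)} and \textup{(b)}, moreover, $\phi^2\nmid\chi_A$ in $\FF_2[t]$.
\item The irreducible factors of $\chi_A$ in $\FF_2[t]$ of degree at most $b$ have total degree less than $r$, counted with multiplicity.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition \ref{compare}, it is enough to treat $U_2$ and $U^0$. We first count the matrices $Z\in\FF_2^{n\times k}$ of rank $k$ with a given Gram matrix. Put $k'=\min(k,\lfloor n/2\rfloor)$. Column $j$ satisfies $j-1$ independent linear equations. Since $z\cdot z=z\cdot\one$, it satisfies one more, unless $\one$ is in the span of the earlier columns. If $\one$ is not in the span of the first $k'$ columns, the count is at most $2^{nk-\binom k2-k'}$. If $\one$ enters the span at step $j\le k'$, then column $j$ has at most $2^{j-1}$ values, and this bound is multiplied by $2^{j+k'-n-1}$. These factors sum to at most $1$. By \eqref{unif}, the expected number of such $Z$ with $AZ=Z\Theta$, for a given $\Theta$, is at most
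\begin{equation}\label{gram}
2^{1-k'}\ \text{ for }U_2,\qquad 2^{1+k-k'}\ \text{ for }U^0.
\end{equation}

(1) We may assume $\deg\phi\le n/2$. In characteristic two, $z\cdot z=(z\cdot\one)^2$, so every plane contains an isotropic line. By \eqref{double}, if $\phi^2\mid\chi_A$ then there are at least $q-1$ isotropic eigenvectors. For $U_2$, this has probability $O(q^{-2})$ by \eqref{gram}.

For $U^0$ and $\theta\ne0$, every eigenvector is isotropic, since $\theta\,z\cdot z=z^\T Az=0$. So a pair of eigenvectors has only $q$ possible Gram matrices. Now \eqref{gram} with $k=2\deg\phi$ gives $\PP(d_\mm\ge2)\le2q^2/|\GL_2(\FF_q)|=O(q^{-2})$. In both cases, the sum over $\phi$ is $O(2^{-b})$.

(2) Let $j=\lceil\sqrt b\rceil$. For $\deg\phi\le b$, \eqref{gram} gives $\PP(d_\mm\ge j)\le8q^{-\binom j2}$, so it is likely that all these $d_\mm$ are less than $j$. Suppose that this holds and (2) fails. Then the minimal polynomial of $A$ has a divisor $h$ with $r/j\le\deg h\le r/j+b$, all of whose irreducible factors have degree at most $b$. So $\FF_2^n$ has a submodule isomorphic to $\FF_2[t]/(h)$, with $t$ acting as $A$.

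This submodule has $\prod_{\phi^s\|h}q^s(1-1/q)$ generators $v$. Each gives a matrix $Z=(v,Av,\dots)$ of rank $\deg h$, with $\Theta$ the companion matrix of $h$. The primary components $v_\phi$ of $v$ generate orthogonal submodules, so the Gram matrix is determined by the numbers $v_\phi^\T A^iv_\phi$ with $0\le i<s\deg\phi$. This leaves at most $q^s$ choices for each $\phi$. For $U^0$, the numbers with odd $i$ vanish, which leaves at most $2q^{s/2}$ choices. If moreover $s=1$ and $\phi\ne t$, there is only one choice, because the eigenvectors are isotropic. By \eqref{gram}, the submodule exists with probability at most $2\prod_{\phi^s\|h}4q^{-\max(1,s/2)}$ in both cases. Insert the factor $\exp((\deg h-r/j)/b)\ge1$ and sum over $h$. The total is at most
\[
2e^{-r/(jb)}\prod_{\deg\phi\le b}(1+C/q)\le b^Ce^{-b}.\qedhere
\]
\end{proof}

\section{Large residue fields and the sieve}\label{sec:large}

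\subsection{Exposing one row}
For $j\le j_0=\lfloor\kappa n/2\rfloor$, define $A^{(j)}$ by deleting the last $j$ rows of $M$ in model (a), and the last $j$ rows and columns of $A$ otherwise. Each $A^{(j)}$ satisfies Assumption \ref{model} with $\kappa/2$ in place of $\kappa$. Let $B=A^{(1)}$. Then
\[
A=B+xx^\T\qquad\text{or}\qquad A=\begin{pmatrix}B&x\\x^\T&a\end{pmatrix},
\]
where $x$ is a uniform $0/1$ vector and $B,x,a$ are independent. With $\omega=1$ in the first case and $\omega=t-a$ in the second,
\begin{equation}\label{schur}
\chi_A=\omega\chi_B-x^\T\adj(t-B)x.
\end{equation}

\begin{lemma}\label{step}
The space $E_\mm(B)\cap x^\perp$ embeds in $E_\mm(A)$ with codimension at most one. If $x$ is not orthogonal to $E_\mm(B)$, then $d_\mm(A)=d_\mm(B)-1$. The same holds for real eigenspaces.
\end{lemma}

\begin{proof}
An eigenvector of $A$ satisfies $(\theta-B)z=sx$. In the first case the eigenvector is $z$ and $s=x\cdot z$, and in the second case it is $(z,s)$. The eigenvectors with $s=0$ form a copy of $E_\mm(B)\cap x^\perp$. Pairing the equation with a vector of $E_\mm(B)$ that is not orthogonal to $x$ forces $s=0$.
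\end{proof}

Call a set $J$ of coordinates \emph{dissociated} for a vector $z$ if the subset sums of $(z_i)_{i\in J}$ are distinct. In that case, $z\cdot x$ takes each value with probability at most $2^{-|J|}$. The following deterministic lemma takes the place of an inverse Littlewood--Offord theorem.

\begin{lemma}\label{dissociated}
Let $B$ be a symmetric integer matrix of size at most $n$, with entries bounded by $n^2$, whose real eigenvalues all have degree greater than $r$. Then every real eigenvector of $B$, and every nonzero $z\in E_\mm(B)$ with $q_\mm>X$, has a dissociated set of size $r$.
\end{lemma}

\begin{proof}
Suppose that a maximal dissociated set $J$ has size less than $r$. Then $z=\Gamma z_J$, where $\Gamma$ has entries in $\{0,\pm1\}$ and its rows indexed by $J$ form the identity matrix. Let $B_0$ consist of the rows of $B\Gamma$ indexed by $J$, and let $C_0=B\Gamma-\Gamma B_0$. Then $B_0z_J=\theta z_J$ and $C_0z_J=0$. In particular, $\theta$ has degree less than $r$ over the prime field. This settles the real case.

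In characteristic $p$, stack the integer matrices $C_0B_0^i$ for $0\le i<|J|$. The complex kernel of the stacked matrix is invariant under $B_0$. If it were nonzero, it would contain an eigenvector $y$ of $B_0$, and $\Gamma y$ would be an eigenvector of $B$ with an eigenvalue of degree less than $r$. So the stacked matrix has a nonzero maximal minor, of absolute value at most $n^{O(r^2)}$. It annihilates $z_J\ne0$, so $p$ divides this minor. Hence $q_\mm\le p^r\le n^{O(r^3)}<X$, a contradiction.
\end{proof}

We next exclude eigenspaces of dimension three by the watch-list argument of \cite{TV,NW}.

\begin{lemma}\label{chain}
It is likely that $d_\mm(A^{(j)})\le2$ for $j=1,2$ and all $\mm$ with $q_\mm>X$.
\end{lemma}

\begin{proof}
By Lemma \ref{lowdegree}, it is likely that Lemma \ref{dissociated} applies to all the $A^{(j)}$. Expose these matrices in the order $j=j_0,j_0-1,\dots$. At each step, the new vector is orthogonal to some real eigenspace with probability at most $n2^{-r}$. If this does not happen, then by Lemma \ref{step} each real multiplicity $d$ becomes at most $\max(d-1,1)$. Initially $d\le n/r$, because conjugate eigenvalues have equal multiplicities. So it is likely that $A^{(j)}$ has simple real spectrum for all $j\le j_1=\lfloor j_0/2\rfloor$.

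Let $f$ be the characteristic polynomial of such a matrix. The ring $\ZZ[t]/(f,f')$ has order $|\operatorname{disc}f|\le(2n^3)^{n^2}$. Every $\mm$ with $d_\mm\ge2$ contains $(f,f')$, so there are at most $n^3$ such ideals. By Lemmas \ref{step} and \ref{dissociated}, it is likely that at every remaining step, each $d_\mm$ with $q_\mm>X$ becomes at most $\max(d_\mm-1,2)$.

It remains to see that these multiplicities are $o(n)$ at time $j_1$. If the multiplicity is $d$, then $f$ and all entries of the adjugate of $t-A^{(j_1)}$ lie in $\mm^{d-1}$. Hence $(f,f')\subset\mm^{d-1}$. The latter ideal has index $q^{d(d-1)/2}$, so $d(d-1)\le Cn^2(\log n)/r^4$.
\end{proof}

\subsection{The sieve over all characteristics}
The Schwartz--Zippel lemma says nothing about polynomials of large degree on the cube. The following substitute does, for polynomials in a few linear forms. If $L$ is a linear form in characteristic two, let $L^{[j]}$ be obtained by raising its coefficients to the power $2^j$.

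\begin{lemma}\label{frobenius}
Let $L=(L_1,\dots,L_s)$ be linear forms in $\nu\le n$ variables over a field $K$ of characteristic two. Suppose that the forms $L_i^{[j]}$ with $i\le s$ and $0\le j<b$ are linearly independent. If $F$ is a nonzero polynomial over $K$ of degree at most $D$, and $\beta$ is uniform on $\FF_2^\nu$, then
\[
\PP\big(F(L(\beta))=0\big)\le2nD2^{-b}.
\]
\end{lemma}

\begin{proof}
We first show that no nonzero polynomial of degree less than $2^b$ vanishes on all of $L(\FF_2^\nu)$. On the cube, $L_i(\beta)^{2^j}=L_i^{[j]}(\beta)$. Expanding the exponents in base two, distinct monomials in the $L_i$ become the products of distinct subsets of the forms $L_i^{[j]}$. Filter the $K$-valued functions on the cube by degree. The associated graded algebra is $K[\beta]/(\beta_1^2,\dots,\beta_\nu^2)$, which in characteristic two is the exterior algebra of the space of linear forms. Products of distinct subsets of an independent family are linearly independent in that algebra. Hence they are linearly independent as functions.

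Now let $\varepsilon>0$ be the probability in question, and let $\ell=\lceil n/\varepsilon\rceil$. Since $2^n(1-\varepsilon)^\ell<1$, some $\ell$ translates of the zero set, by vectors $\gamma_1,\dots,\gamma_\ell$, cover $\FF_2^\nu$. The nonzero polynomial $\prod_iF(y+L(\gamma_i))$ then vanishes on $L(\FF_2^\nu)$. Hence $2^b\le\ell D\le2nD/\varepsilon$.
\end{proof}

We use Siegel's lemma in the following form \cite[Lemma 2.9.1]{BG}. A homogeneous linear system with $N$ unknowns, at most $N/2$ equations, and integer coefficients bounded by $T\ge1$ has a nonzero integer solution bounded by $NT$.

\begin{theorem}\label{sieve}
It is likely that $d_\mm(A)\le1$ for every maximal ideal with $q_\mm>X$. The same holds for $B$.
\end{theorem}

\begin{proof}
The proof for $B$ is the same, with $A^{(2)}$ in place of $A^{(1)}$, so we consider $A$. Condition on $a$, and on a matrix $B$ that satisfies the conclusions of Lemmas \ref{lowdegree}, \ref{modtwo} and \ref{chain} together with the following property modulo $2$.
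\begin{itemize}
\item[($*$)] Let $i_0$ be an index and $I$ a set of $b$ other indices. Let $v$ range over $\one$, the $\mathbf e_i$ with $i\in I\cup\{i_0\}$, and, in models (a) and (b), the vector $\diag B$. Then the vectors $(B+\mathbf e_{i_0}\mathbf e_{i_0}^\T)^jv$ with $0\le j\le b+1$ are linearly independent.
\end{itemize}
To see that ($*$) is likely, replace $B\bmod2$ by $U_2$ or $U^0$ and condition on its diagonal. The vectors $v$ are independent for all choices of $i_0$ and $I$, except with probability $O(e^{-cn})$. Now apply the last part of Lemma \ref{krylov} to each of the at most $n^{b+1}$ choices.

If $d_\mm(A)\ge2$, then $\chi_B\in\mm$ by Lemma \ref{step}. So it suffices to fix one of the at most $n$ monic irreducible factors $g$ of $\chi_B$ and to treat the ideals that contain $g$. We regard them as maximal ideals of $R=\ZZ[t]/(g)=\ZZ[\lambda]$.

\emph{Step 1. Two equations.}
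Since $\deg g>r$, Lemma \ref{modtwo} gives a prime $\qq$ of $\QQ(\lambda)$ above $2$ such that the residue $\vartheta$ of $\lambda$ has degree greater than $b$ over $\FF_2$, and $\vartheta-B$ has corank one. The matrix $\adj(\vartheta-B)$ is symmetric of rank one, so it has a nonzero diagonal entry. To simplify notation, assume that it is the first. Put
\[
B_1=B+\mathbf e_1\mathbf e_1^\T,\qquad H=\adj(\lambda-B_1),\qquad\delta=\det(\lambda-B_1),\qquad u=H\mathbf e_1 .
\]
Then $u_1=\adj(\lambda-B)_{11}=-\delta$, and this element is a unit at $\qq$. Also $(\lambda-B)u=(\delta+u_1)\mathbf e_1=0$.

Suppose that $d_\mm(A)\ge2$ and $\delta\notin\mm$. Then $u$ spans $E_\mm(B)$, and it is orthogonal to $x$ by Lemma \ref{step}. Moreover, $E_\mm(A)$ contains a nonzero vector with first coordinate zero, so $\theta$ is an eigenvalue of $A+\mathbf e_1\mathbf e_1^\T$. Applying \eqref{schur} to that matrix, we obtain
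\begin{equation}\label{equations}
u\cdot x\in\mm,\qquad x^\T Hx-\omega(\lambda)\delta\in\mm .
\end{equation}

For $y\in R$, let $|y|_1$ be the sum of the absolute values of its coefficients in the basis of powers of $\lambda$. The coefficients of $g$ are at most $n^{O(n)}$, so $|yy'|_1\le e^{n^3}|y|_1|y'|_1$. The elements $\delta$, $\omega(\lambda)$ and $H_{ij}$ satisfy $|y|_1\le e^{n^3}$. Taking the norm to $\QQ$, we see that for $T\ge1$,
\begin{equation}\label{few}
\text{a nonzero $y$ with $|y|_1\le e^{Tn^3}$ lies in $O(Tn^4)$ maximal ideals of $R$.}
\end{equation}

\emph{Step 2. A first list.}
By Lemma \ref{dissociated}, we can choose a set $I\not\ni1$ of size $b$ that is dissociated for $u$. Let $\mathcal L$ consist of the maximal ideals that contain $\delta$, or contain $u\cdot\gamma$ for some nonzero $\gamma\in\{0,\pm1\}^I$. This list depends only on $B$ and $g$, and $|\mathcal L|=O(3^bn^4)$ by \eqref{few}.

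Let $\mm\in\mathcal L$ have $q_\mm>X$. Since $d_\mm(B)\le2$, Lemma \ref{step} shows that $d_\mm(A)\ge2$ only if $x$ is orthogonal to $E_\mm(B)\ne0$. By Lemma \ref{dissociated}, this has probability at most $2^{-r}$. So $\mathcal L$ contributes $O(3^bn^42^{-r})$ in total.

\emph{Step 3. The auxiliary polynomial.}
Write $x=\alpha+\beta$, with $\alpha$ supported on $I$ and $\beta$ supported off $I$. Define
\[
\Psi(\beta)=\big(u\cdot\beta,\ \beta^\T H\beta,\ ((H\beta)_i)_{i\in I}\big)\in R^{b+2}.
\]
Then \eqref{equations} says that $(y_1,y_2,w)=\Psi(\beta)$ satisfies, modulo $\mm$,
\begin{equation}\label{subspace}
y_1=-u\cdot\alpha,\qquad y_2=\omega(\lambda)\delta-\alpha^\T H\alpha-2\alpha\cdot w .
\end{equation}
We seek a nonzero $F\in R[y_1,y_2,w]$ of degree at most $D$ that vanishes identically under the substitution \eqref{subspace}, for every $\alpha\in\{0,1\}^I$. This is a linear system over $\ZZ$ with $\binom{D+b+2}{b+2}\deg g$ unknowns and $2^b\binom{D+b}b\deg g$ equations. The ratio of these two numbers is at least $D^22^{-b}(b+2)^{-2}\ge2$, and the coefficients are bounded by $\exp(O(Dn^3))$. Siegel's lemma provides such an $F$, with coefficients of size $\exp(O(Dn^3))$. It does not depend on $x$.

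Fix $\beta$ with $F(\Psi(\beta))\ne0$. If $\mm\notin\mathcal L$ satisfies \eqref{equations} for some $\alpha$, then $F(\Psi(\beta))\in\mm$. By \eqref{few}, there are $O(Dn^4)$ such ideals. Each of them satisfies \eqref{equations} for at most one $\alpha$, since otherwise it would contain some $u\cdot(\alpha-\alpha')$ and belong to $\mathcal L$. Hence the probability over $\alpha$ that $d_\mm(A)\ge2$ for some $\mm\notin\mathcal L$ is $O(Dn^42^{-b})$.

\emph{Step 4. Nonvanishing.}
Divide $F$ by a coefficient of least valuation at $\qq$, and reduce modulo $\qq$. This gives a nonzero polynomial $\overline F$. Let $G(t)=(t-B_1)^{-1}$ over $\FF_2(t)$, and put $\vartheta_j=\vartheta^{2^j}$. The elements $\vartheta_0,\dots,\vartheta_b$ are distinct and nonzero, and none is an eigenvalue of $B_1$.

Modulo $\qq$ we have $H=\delta G(\vartheta)$ and $\beta^\T H\beta=\sum_iH_{ii}\beta_i$. So the coordinates of $\Psi$ reduce to linear forms in $\beta$. Up to nonzero scalars, their $j$-th twists have the coefficient vectors
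\begin{equation}\label{twists}
G(\vartheta_j)\mathbf e_i\quad(i\in I\cup\{1\}),\qquad\diag G(\vartheta_j),
\end{equation}
restricted to the complement of $I$. Take diagonal entries in the identity $G=G(t-B_1)G$. The off-diagonal terms of $B_1$ cancel in pairs, and $G_{ik}(t)^2=G_{ik}(t^2)$. Therefore
\[
\diag G(\vartheta_j)=G(\vartheta_{j+1})\big(\vartheta_j\one+\diag B+\mathbf e_1\big).
\]

Suppose that a linear combination of the vectors \eqref{twists} with $j<b$, with coefficients $c_{ij}$ and $c_j$ respectively, equals $\sum_{i\in I}c_i'\mathbf e_i$. Multiply by $\prod_{j\le b}(\vartheta_j-B_1)$. We obtain a relation $\sum_vP_v(B_1)v=0$ over the vectors $v$ in ($*$), with $\deg P_v\le b+1$. So every $P_v$ vanishes. For $v=\one$, this says that $\sum_jc_j\vartheta_j/(\vartheta_{j+1}-t)=0$, so all $c_j$ vanish. For $v=\mathbf e_i$, it then says that $\sum_jc_{ij}/(\vartheta_j-t)$ is constant, so all $c_{ij}$ vanish.

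Thus Lemma \ref{frobenius} applies to $\overline F$, and $\PP(F(\Psi(\beta))=0)\le2nD2^{-b}$. Adding the bounds from Steps 2--4 and summing over $g$ gives $O(n^53^b2^{-r}+n^5D2^{-b})=O(e^{-cb})$.
\end{proof}

\subsection{The sieve in a fixed characteristic}
Fix an odd prime $p$, and work over $\FF_p$. Let $f=\chi_B$ and $G(t)=(t-B)^{-1}$. If a monic polynomial $h$ is coprime to $f$, then
\[
G(t)\equiv-h(B)^{-1}\,\frac{h(t)-h(B)}{t-B}\pmod{h(t)}.
\]
The coefficients of $(h(t)-h(s))/(t-s)$, as a polynomial in $s$, form a basis of $\FF_p[t]/(h)$. So there is a linear bijection $\psi\mapsto P_\psi$, from the linear functionals on $\FF_p[t]/(h)$ to the polynomials of degree less than $\deg h$, such that
\begin{equation}\label{bezout}
\psi(G(t))=h(B)^{-1}P_\psi(B),
\end{equation}
where $\psi$ is applied entrywise.

Choose an irreducible polynomial $\phi_0$ of degree $r$, with a root $\theta_0$. Put $R_0=\FF_p[t]/(\phi_0^2)$ and $s=b+1$.

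\begin{lemma}\label{resolvent}
Let $V$ be a deterministic matrix over $\FF_p$ with $s$ linearly independent columns. For every symmetric $S_0\in R_0^{s\times s}$,
\[
\PP\big(\phi_0\nmid f\text{ and }V^\T GV\equiv S_0\bmod\phi_0^2\big)\le2|R_0|^{-\binom{s+1}2}.
\]
\end{lemma}

\begin{proof}
Identify $R_0^s$ with $\FF_p^k$, where $k=2rs$. Then $GV$ and $V$ become matrices $Z$ and $\widetilde V$ over $\FF_p$ with $k$ columns, and $BZ=Z\Theta-\widetilde V$, where $\Theta$ represents multiplication by $t$. By \eqref{bezout} and Lemma \ref{krylov}, $Z$ has rank $k$ except with probability $O(e^{-cn})$. It therefore suffices to bound the expected number of solutions $Z$ of rank $k$ with $V^\T Z=S_0$. This is a counting function, so we may replace $B$ by $U_p$.

The condition $V^\T Z=S_0$ defines an affine space of codimension $sk$, and it fixes $Z^\T\widetilde V$. By \eqref{unif}, only those $Z$ for which $Z^\T Z\Theta-Z^\T\widetilde V$ is symmetric contribute. This is an affine condition on $Z^\T Z$. Its homogeneous solutions are the symmetric forms for which $t$ is self-adjoint. They correspond to symmetric $R_0$-bilinear forms on $R_0^s$, so there are $|R_0|^{\binom{s+1}2}$ of them.

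For $Z$ uniform on the affine space, $Z^\T Z$ takes each value with probability $p^{-\binom{k+1}2}+O(p^{-n/3})$. Indeed, each nontrivial character gives a quadratic phase of rank at least $n-1-2sk$. The expectation is therefore at most
\[
p^{-sk+\binom k2-\binom{k+1}2}|R_0|^{\binom{s+1}2}+O(e^{-cn})=|R_0|^{-\binom{s+1}2}+O(e^{-cn}).
\]
The main term is $e^{-o(n)}$, so it absorbs the errors.
\end{proof}

\begin{proposition}\label{vertical}
It is likely that $\phi^2\nmid\chi_A$ for every irreducible $\phi\in\FF_p[t]$ with $p^{\deg\phi}>X$.
\end{proposition}

\begin{proof}
We consider only such $\phi$, write $\theta$ for a root of $\phi$, and condition on $a$.

\emph{Step 1. A single polynomial.}
We claim that $B$ is likely to satisfy
\begin{equation}\label{single}
\PP\big(\chi_A(\theta)=0\mid B\big)\le2^{1-r/2}\quad\text{for all }\phi.
\end{equation}
If $\phi\mid f$, then $d_\mm(B)=1$ by Theorem \ref{sieve}. By \eqref{schur}, $\chi_A(\theta)$ is a nonzero multiple of $(z\cdot x)^2$, where $z$ is the eigenvector of $B$. So Lemmas \ref{lowdegree} and \ref{dissociated} give \eqref{single}.

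If $\phi\nmid f$, the event is $x^\T G(\theta)x=\omega(\theta)$, and we decouple as in \cite{CTV}. Resample the first $r$ coordinates of $x$ and subtract the two equations. By the Cauchy--Schwarz inequality, the square of the probability is at most $2^{-r}$ plus the largest atom of $\sum_{i>r}(G(\theta)y)_ix_i$, over nonzero $y\in\{0,\pm1\}^r$. By Lemma \ref{krylov}, it is likely that $y,By,\dots,B^{2r}y$ are independent for all these $y$. By \eqref{bezout}, the coordinates of $G(\theta)y$ then span an $\FF_p$-space of dimension at least $2r$. So at least $r$ of the coordinates with $i>r$ are independent, and the atom is at most $2^{-r}$.

\emph{Step 2. A first list.}
Let $I=\{1,\dots,b\}$. A matrix $S$ modulo $\phi_0^2$ is the same as the pair $(S(\theta_0),S'(\theta_0))$. Combining Lemma \ref{resolvent} with \eqref{one} and the Schwartz--Zippel lemma, we see that for $S=V^\T GV$ and a nonzero polynomial $P$ over $\FF_{p^r}$ in the upper-triangular entries of two symmetric matrices,
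\begin{equation}\label{dense}
\PP\big(\phi_0\mid f\ \text{ or }\ P(S(\theta_0),S'(\theta_0))=0\big)\le C(1+\deg P)p^{-r}.
\end{equation}
Take $V=(\mathbf e_1,\dots,\mathbf e_s)$ and linear $P$. It is then likely that none of the at most $p^{b^2}$ nontrivial $\FF_p$-linear combinations of the functions $G_{ij}(t)$, with $i<j\le b$, vanishes identically. Let $\mathcal L$ consist of the $\phi$ that divide $f$ or the numerator of one of these combinations. This list depends only on $B$, and $|\mathcal L|\le np^{b^2}$. By \eqref{single}, it is likely that no member of $\mathcal L$ divides $\chi_A$.

Write $x=\alpha+\beta$ as before. For fixed $\beta$ and $\phi\notin\mathcal L$, we claim that the set $\mathcal A$ of those $\alpha$ with $\chi_A(\theta)=0$ has at most $b+1$ elements. On $\mathcal A$, the sum $\sum_{i<j\le b}2G_{ij}(\theta)\alpha_i\alpha_j$ equals an affine function of $\alpha$. Its coefficients are linearly independent over $\FF_p$, so each $\alpha_i\alpha_j$ agrees on $\mathcal A$ with an affine function over $\FF_p$. The affine functions on $\mathcal A$ therefore form an algebra that separates points. So every function on $\mathcal A$ is affine, which proves the claim.

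\emph{Step 3. The auxiliary polynomial.}
We may assume $\beta\ne0$. Take $V=(\mathbf e_1,\dots,\mathbf e_b,\beta)$, and let $\widehat S$ be $V^\T GV$ with $\omega$ subtracted from its last diagonal entry. Put $\hat\alpha=(\alpha,1)$. If $\phi\nmid f$ and $\phi^2\mid\chi_A$, then \eqref{schur} gives
\[
\hat\alpha^\T\widehat S(\theta)\hat\alpha=\hat\alpha^\T\widehat S'(\theta)\hat\alpha=0 .
\]
For each $\alpha$, these equations define a subspace of codimension two in the space of pairs of symmetric matrices, which has dimension $\ell=s(s+1)$. Since $\binom{D+\ell}\ell>2^b\binom{D+\ell-2}{\ell-2}$, there is a nonzero deterministic polynomial $F$ over $\FF_p$, of degree at most $D$, that vanishes identically on all these subspaces.

The function $f^{2D}F(\widehat S,\widehat S')$ is a polynomial in $t$ of degree at most $3nD$, and it does not depend on $\alpha$. By \eqref{dense}, applied for each fixed $\beta$, it is likely to be nonzero. It is divisible by every $\phi\notin\mathcal L$ such that $\phi^2\mid\chi_A$ for some $\alpha$. By Step 2, the probability over $\alpha$ that such a $\phi$ occurs is at most $3nD(b+1)2^{-b}=O(e^{-cb})$.
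\end{proof}

\section{Proofs of Main Results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{two}, the admissible ideals with $Y<q_\mm\le X$ contribute at most $C\sum_{q>Y}q\cdot q^{-3}\le C/Y$ to \eqref{tail}. By Theorem \ref{sieve}, those with $q_\mm>X$ contribute $O(e^{-cb})$. This proves \eqref{tail}. The joint convergence is Proposition \ref{local}.

Since $\pi_q(0)+\pi_q(1)=\prod_{j\ge1}(1-q^{-2j-1})$, formula \eqref{euler} holds for the finite set $\{\mm\in\mathcal S:q_\mm\le Y\}$. By \eqref{tail}, passing from this set to $\mathcal S$ changes the probability by at most $C/Y+o(1)$. Now let $Y\to\infty$.
\end{proof}

The remaining proofs use the Euler product for the zeta function of $\FF_p[t]$:
\begin{equation}\label{zeta}
\prod_{\mm\ni p}(1-q_\mm^{-s})=1-p^{1-s}\qquad(s>1).
\end{equation}

\begin{proof}[Proof of Corollary \ref{allfields}]
Eigenvalues are algebraic over the prime field, and ranks do not change under field extension. A degenerate eigenspace in characteristic zero gives one in every characteristic. So the event in question is that $d_\mm(A)\le1$ for all admissible $\mm$. By \eqref{euler} and \eqref{zeta}, its limiting probability is the product of $\prod_{j\ge1}(1-p^{-2j})$ over the admissible primes.
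\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
By \eqref{three}, the probability that $\chi_A$ has a multiple root at some $\mm\ni p$ with $Y<q_\mm\le X$ is at most $C\sum_{p^i>Y}p^{-i}\le C/Y$. The ideals with $q_\mm>X$ contribute $o(1)$, by Proposition \ref{vertical} if $p$ is odd and by Lemma \ref{modtwo} if $p=2$. Apply Proposition \ref{local} to the ideals with $q_\mm\le Y$, and let $Y\to\infty$. The limit is
\[
\prod_{\mm\ni p}(1-q_\mm^{-2})\prod_{j\ge1}(1-q_\mm^{-2j-1})=\Big(1-\frac1p\Big)\prod_{j\ge1}(1-p^{-2j}),
\]
by \eqref{zeta}.
\end{proof}

\begin{remark}
The proof of Theorem \ref{sieve} uses that the entries are uniform modulo $2$, and we have not treated other distributions, such as random signs. Square matrices $M$ are also not covered. The conjecture in \cite{LV} further predicts how often the discriminant is divisible by $p^2$ and how often it is squarefree. Those statements involve congruences modulo $p^2$, and we do not prove them.
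\end{remark}

\end{document}
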